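# Exact classical simulation of $n$ qubits costs $(n+O(1))2^n$ bits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, asymptotically, the expected number of classical bits needed to simulate exactly the transmission of a $d$-dimensional quantum state, or measurements on a maximally entangled state of local dimension $d$. The best known bounds were $\Omega(d)$ and $(3+o(1))\,d\log_2 d$. We prove that the cost is $d\log_2 d+O(d)$, even with unlimited interaction and shared randomness. For one-way protocols we also find the second term: the cost is $d\log_2(ed)+O(\sqrt d\log d)$. The protocol is a variable-length quantizer of the kind Koyuncu and Jafarkhani designed for beamforming. The lower bounds rest on a new inequality for two arbitrary sets with no orthogonal pair between them.

## 1. Problem and results

Throughout, $\log$ is base 2, $C$ denotes absolute constants, and $d$ is sufficiently large. Let $S$ be the unit sphere of $\mathbb C^d$, with uniform probability measure $\sigma$. Let $\mu$ be Haar probability measure on $U(d)$, and write $\langle x,y\rangle=\sum_j\bar x_jy_j$.

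We consider two standard tasks.

* **Prepare and measure (P).** Alice receives $\psi\in S$. Bob receives a finite POVM $(M_b)$ and must output $b$ with probability exactly $\langle\psi,M_b\psi\rangle$.
* **Bell (B).** Alice and Bob receive unitary matrices $U,V$ with columns $u_a,v_b$. They must output $a$ and $b$, respectively, with joint probability exactly $|\langle u_a,v_b\rangle|^2/d$. These are the statistics of a maximally entangled state measured in the bases $\bar U$ and $V$.

A *protocol* uses a shared random variable $\omega$, independent of the inputs, into which private coins are absorbed. For each $\omega$ it is a deterministic binary protocol tree, possibly infinite. Each party's output depends on its own input, the leaf reached, and $\omega$. All maps are jointly measurable. The *cost* is the supremum over inputs of the expected number of bits sent. A protocol is *one-way* if only Alice speaks, so her messages form a prefix-free code for each $\omega$.

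Write $\mathsf P^{\to}_d,\mathsf B^{\to}_d$ for the optimal one-way costs and $\mathsf P^{\leftrightarrow}_d,\mathsf B^{\leftrightarrow}_d$ for the optimal interactive costs.

A protocol for P simulates, at the same cost, any local measurements on any bipartite state whose second factor has dimension $d$. Alice samples her outcome and then runs the protocol on a pure state drawn from a decomposition of Bob's conditional state. Thus $\mathsf B^\to_d\le \mathsf P^\to_d$, and all four costs lie between $\mathsf B^\leftrightarrow_d$ and $\mathsf P^\to_d$.

### Previous results

Two bits suffice for a qubit [4]. De Gois, Santos and Vieira [5] recently showed that 357 bits suffice for a qutrit, and that no bounded message length suffices for $d\ge4$. Expected length is therefore the natural cost in higher dimensions.

* **Lower bounds.** Brassard, Cleve and Tapp [2] proved the bound $\Omega(d)$ in 1999. It extends to expected cost [3]. Montina [7] obtained $d-1$ assuming a double cap conjecture. Montina and Wolf [8] suggested a lower bound of order $d\log d$ for one-way simulation, and derived $\frac12d\log d$ from two unproven hypotheses.
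* **Interactive upper bound.** Massar, Bacon, Cerf and Cleve [3] gave a protocol of cost $(3n+6)2^n+2$ for $d=2^n$.
* **One-way upper bound.** In October 2026, Castellano, Sekatski and Brunner [6] proved that the one-way cost is finite. Their explicit bound is $(3+o(1))\,d\log d$.

To my knowledge, no unconditional superlinear lower bound on the expected cost was known, even for one-way protocols.

### New results

**Theorem 1.**

(a) *For one-way protocols,*
$$d\log(ed)-O(\sqrt{d\log d})\ \le\ \mathsf B^\to_d\ \le\ \mathsf P^\to_d\ \le\ d\log(ed)+O(\sqrt d\,\log d).$$

(b) *For interactive protocols, with $\gamma$ denoting Euler's constant,*
$$\mathsf B^\leftrightarrow_d\ \ge\ d\log d-(1-\gamma)\,d\log e-O(\sqrt{d\log d}).$$

*Both lower bounds hold already for the expected length on independent Haar-random inputs. In particular, all four costs equal $d\log d+O(d)$.*

This closes the gap between [2] and [3] and determines the leading constant. It improves the lower bound by a factor of order $\log d$ and the upper bounds by a factor of 3. The linear term for interactive protocols is not determined here: it lies between $-0.61d$ and $1.45d$.

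The lower bounds come from the following inequality. Let $\nu$ be the law of a uniformly random orthogonal pair in $S\times S$.

**Theorem 2.** *Let $d\ge4$ and $\alpha,\beta>0$. Let $f,g:S\to[0,1]$ be Borel functions with*
$$\int f\,d\sigma\le\alpha,\qquad \int g\,d\sigma\le\beta,\qquad\int f(\psi)g(\phi)\,d\nu=0.$$
*Put $\rho=(\alpha\beta)^{1/(2d)}$. For an absolute constant $C_0$ and all $0<\varepsilon<1$,*
$$\iint f(\psi)g(\phi)\,\mathbf 1\{|\langle\psi,\phi\rangle|\le(1-\varepsilon)\rho\}\,d\sigma(\psi)\,d\sigma(\phi)\ \le\ C_0\,d^3e^{-\varepsilon^2d}\,\alpha\beta .$$

So two sets that avoid the single inner product $0$ almost avoid a whole disc of radius nearly $\rho$.

The radius is asymptotically sharp. For fixed $r\in(0,1)$, the caps $\{|\psi_1|^2>1-r^2\}$ and $\{|\phi_1|>r\}$ have no orthogonal pair between them. Their measures are $r^{2d-2}$ and $(1-r^2)^{d-1}$. Both $\rho$ and the typical value of $|\langle\psi,\phi\rangle|$ tend to $r\sqrt{1-r^2}$.

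### Methods and credit

Koyuncu and Jafarkhani [1] quantize a channel vector in $\mathbb C^d$ with zero outage distortion at finite expected rate, although no fixed-length quantizer can do so. They send the *first codeword that is good enough*, rather than the nearest one. Their codebook is *infinite and layered*, and its deep layers are needed with geometrically small probability.

Our protocol applies these two ideas to the Born rule. A first-fit encoder, with a carefully chosen random notion of "good enough", handles all but an $O(d^{-1/2})$ fraction of runs. A layered dyadic codebook makes the statistics exact in the remaining runs. First-fit search through a shared random list goes back, in entanglement simulation, to Steiner [15]. The decoder of the layered stage is essentially that of [3, 6]. The new part of the protocol is the main stage, with its multiplicative error bound (Lemma 3).

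Orthogonality-avoiding sets were used for lower bounds in [7]. The impossibility proof in [5] shows that a first derivative vanishes at orthogonality. We use $d-3$ vanishing derivatives, controlled by the sharp Hausdorff–Young inequality. Theorem 2 is a nonconvex relative of the Blaschke–Santaló inequality, of which Bianchi and Kelly [14] gave a Fourier proof. The recent proof of the real double cap conjecture [10] bounds the measures of avoiding sets, whereas we need the distribution of their inner products. We do not use it.

## 2. Proof of Theorem 2

We use two classical facts.

**Sharp Hausdorff–Young inequality [12].** On $\mathbb R^N$, let $\hat F(\xi)=\int F(x)e^{-2\pi i x\cdot\xi}dx$. For $0\le\theta\le\frac12$, with $0^0=1$,
$$\|\hat F\|_{1/\theta}\le\big(\theta^\theta(1-\theta)^{\theta-1}\big)^{N/2}\,\|F\|_{1/(1-\theta)}.\tag{1}$$

**Bessel polynomials.** For $m\ge1$ let
$$P(s)=\sum_{k=0}^m\frac{m!\,(2m-k)!}{(2m)!\,k!\,(m-k)!}(2s)^k .$$
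This is the multiple of $s^{m+1/2}e^sK_{m+1/2}(s)$ with $P(0)=1$. The integral formula [13, 10.32.10] gives $P(s)=e^s\,\mathbb E\,e^{-s^2/(4\Gamma)}$ for $s>0$, where $\Gamma$ is a Gamma variable of shape $m+\frac12$. Since $\mathbb E[1/\Gamma]=1/(m-\frac12)$, Jensen's inequality yields
$$P(s)\ge\exp\Big(s-\frac{s^2}{4m-2}\Big)\qquad(s>0).\tag{2}$$
The formula for the squared modulus of a spherical Hankel function [13, §10.49(iv)] gives, for real $s$,
$$|P(is)|^2=\sum_{k=0}^mc_ks^{2k},\qquad c_k=\frac{b_{m-k}}{b_m}\cdot\frac{(2m-k)!}{k!\,(2m)!},\qquad b_j=4^{-j}\binom{2j}{j}.\tag{3}$$
In particular, $|P(is)|$ increases with $|s|$. Also $b_{m-k}/b_m\le2\sqrt m$.

Theorem 2 is trivial for $\varepsilon<d^{-1/2}$, so assume $\varepsilon\ge d^{-1/2}$.

### Step 1: separating the inner products from zero

Let $A$ and $B$ be the sets of Lebesgue density points of $\{f>0\}$ and $\{g>0\}$. We claim that no $\psi\in A$ is orthogonal to any $\phi\in B$ (compare [11]).

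Suppose such a pair exists. For Haar-random $W$, the pair $(W\psi,W\phi)$ has law $\nu$, so $f(W\psi)g(W\phi)=0$ almost surely. The map $W\mapsto W\psi$ is a smooth submersion, hence a projection in local coordinates. The identity is therefore a density point of $\{W:f(W\psi)>0\}$. Likewise it is a density point of $\{W:g(W\phi)>0\}$. These two sets then intersect in positive measure, a contradiction.

Take compact sets $A'\subset A$ and $B'\subset B$, and a number $\kappa\in(0,1)$. Let $\Omega=\pi^d/d!$ be the volume of the unit ball of $\mathbb C^d$. Define
$$F(x)=\frac{f(x/|x|)}{\alpha\Omega}\,\mathbf 1\{\kappa\le|x|\le1,\ x/|x|\in A'\},$$
and define $G$ in the same way from $g,\beta,B'$.

Let $h$ be the image of the measure $F(x)G(y)\,dx\,dy$ under $(x,y)\mapsto\langle x,y\rangle$. Its support is a compact subset of $\mathbb C\setminus\{0\}$. It suffices to prove
$$h\big(\{|z|\le(1-\varepsilon)\rho\}\big)\le C_0d^3e^{-\varepsilon^2d}.\tag{4}$$
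Indeed, $|\langle x,y\rangle|\le|\langle x/|x|,y/|y|\rangle|$ in the unit ball. The theorem then follows from polar coordinates and the Lebesgue density theorem, on letting $\kappa\to0$ and letting $A',B'$ exhaust $A,B$ in measure.

### Step 2: Fourier decay

For $t\in\mathbb C$, put
$$\chi(t)=\int e^{-i\operatorname{Re}(\bar tz)}\,h(dz)=\int F(x)\,\hat G\Big(\frac{tx}{2\pi}\Big)\,dx .$$
Let $N=2d$, let $k\in\{0,\dots,d\}$, and put $\theta=k/N$. Since $\|F\|_1\le1$ and $\|F\|_\infty\le(\alpha\Omega)^{-1}$, we have $\|F\|_{1/(1-\theta)}\le(\alpha\Omega)^{-\theta}$. The analogous bound holds for $G$. Hölder's inequality, a change of variables and (1) give, for $t\ne0$,
$$|\chi(t)|\le\big(\theta^\theta(1-\theta)^{\theta-1}\big)^d\Big(\frac{2\pi}{|t|}\Big)^k(\alpha\beta\Omega^2)^{-\theta}.$$
Here $(\alpha\beta)^\theta=\rho^k$. Also $\Omega^{-2\theta}=\pi^{-k}(d!)^{k/d}\le e\sqrt d\,(d/(e\pi))^k$, because $d!\le e\sqrt d\,(d/e)^d$. Squaring gives
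$$(\rho|t|)^{2k}|\chi(t)|^2\le e^2d\,\frac{(k/e)^k\,(N/e)^N}{((N-k)/e)^{N-k}}.$$
The sequence $j!/(j/e)^j$, $j\ge0$, starts at 1 and increases. Hence
$$(\rho|t|)^{2k}|\chi(t)|^2\le e^2d\,Q_k,\qquad Q_k:=\frac{k!\,(2d)!}{(2d-k)!}\qquad(0\le k\le d).\tag{5}$$

### Step 3: matching the decay with a polynomial

Take $m=d-3$. The coefficients in (3) nearly cancel the bounds in (5). For $0\le k\le m$,
$$c_kQ_k\le2\sqrt m\,\prod_{j=1}^6\frac{2m+j}{2m-k+j}\le128\sqrt d,\qquad Q_{k+3}\le(2d^2)^3Q_k .$$
Apply (5) to each term of (3), once with index $k$ and once with index $k+3$. This gives
$$|P(i\rho|t|)\chi(t)|^2\le Cd^{5/2}\min\Big\{1,\Big(\frac d{\rho|t|}\Big)^6\Big\}.$$
Taking square roots and integrating over the plane,
$$I:=\int_{\mathbb C}|P(i\rho|t|)\chi(t)|\,dt\le Cd^{13/4}\rho^{-2}.\tag{6}$$
In particular, $(1+|t|)^m\chi$ is integrable. By Fourier inversion, $h$ has a nonnegative $C^m$ density
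$$h(z)=(2\pi)^{-2}\int\chi(t)\,e^{i\operatorname{Re}(\bar tz)}\,dt .$$

### Step 4: a Chernoff bound

Fix $\zeta\in\mathbb C$ with $|\zeta|=1$, and set $H(r)=h(r\zeta)$ for $r\ge0$. Applying the differential operator $P(\rho\,\partial_r)$ multiplies the last integrand by $P(i\rho\operatorname{Re}(\bar t\zeta))$. This factor has modulus at most $|P(i\rho|t|)|$. Thus $|P(\rho\,\partial_r)H|\le I$.

By Step 1, $H$ has compact support in $(0,\infty)$, so integration by parts produces no boundary terms. For $s>0$,
$$P(s)\int_0^\infty e^{-sr/\rho}H(r)\,dr=\int_0^\infty e^{-sr/\rho}\,P(\rho\,\partial_r)H(r)\,dr\le\frac{\rho I}s .$$
Now use $H\ge0$, polar coordinates, (2) and (6):
$$h\big(\{|z|\le(1-\varepsilon)\rho\}\big)\le2\pi\rho\,e^{(1-\varepsilon)s}\,\frac{\rho I}{sP(s)}\le\frac{Cd^{13/4}}s\exp\Big(-\varepsilon s+\frac{s^2}{4m-2}\Big).$$
Choose $s=\varepsilon(2m-1)$, which is at least $\sqrt d/4$. The exponent becomes $-\varepsilon^2(d-\frac72)$. This proves (4), and hence Theorem 2. ∎

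## 3. The lower bounds

Fix an exact protocol for task B with finite cost, and let $L$ be the number of bits sent. Set
$$\varepsilon=4\sqrt{(\ln d)/d},\qquad\delta=C_0d^3e^{-\varepsilon^2d}=C_0d^{-13}.$$
Note that $2d\log(1-\varepsilon)=-O(\sqrt{d\log d})$.

For a Borel set $X\subset U(d)$, let $f_{X,a}(\psi)=\mu(X\mid\text{column }a\text{ equals }\psi)$. The conditional measure is the invariant one on that fibre. Then $0\le f_{X,a}\le1$ and $\int f_{X,a}\,d\sigma=\mu(X)$.

For fixed $\omega$, the inputs that reach a given leaf and produce given outputs $(a,b)$ form a rectangle $X\times Y$. There are countably many such rectangles. For almost every $\omega$, all of them satisfy
$$\int f_{X,a}(\psi)\,f_{Y,b}(\phi)\,d\nu=0.\tag{7}$$
To see this, fix $(a,b)$ and draw $(\psi,\phi)\sim\nu$. Then draw $U,V$ independently from Haar measure conditioned on $u_a=\psi$ and $v_b=\phi$. The left side of (7) is the probability that $(U,V)\in X\times Y$. By exactness, the outputs $(a,b)$ have probability zero on every such input. Fubini's theorem gives (7).

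### 3.1 Interactive protocols: proof of Theorem 1(b)

Let $U,V$ be independent and Haar. Let $R$ be the rectangle containing $(U,V)$, let $|R|$ be its $\mu\otimes\mu$-measure, and let $(a,b)$ be its outputs. Put $Z=|\langle u_a,v_b\rangle|^2$.

Each leaf carries at most $d^2$ rectangles. Kraft's inequality therefore gives $\mathbb E[2^{-L}/|R|]\le d^2$. By Jensen's inequality,
$$\mathbb EL\ge\mathbb E\log(1/|R|)-2\log d.\tag{8}$$

Apply Theorem 2 to (7) for each rectangle of positive measure, with $\alpha=\mu(X)$ and $\beta=\mu(Y)$. Summing over rectangles shows that the event
$$\mathcal E=\{Z\le(1-\varepsilon)^2|R|^{1/d}\}$$
has probability at most $\delta$. Outside $\mathcal E$,
$$\log(1/|R|)\ge d\log(1/Z)+2d\log(1-\varepsilon).$$
On $\mathcal E$ we use only $\log(1/|R|)\ge0$. By Cauchy–Schwarz,
$$\mathbb E\log(1/|R|)\ge d\,\mathbb E\log(1/Z)-d\sqrt{\delta\,\mathbb E\log^2Z}+2d\log(1-\varepsilon).\tag{9}$$

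For each fixed pair of indices, $|\langle u_a,v_b\rangle|^2$ has density $(d-1)(1-z)^{d-2}$ on $(0,1)$. By exactness, $Z$ therefore has the Beta$(2,d-1)$ density $d(d-1)z(1-z)^{d-2}$. Hence $\mathbb E\log^2Z\le Cd^2$, and
$$\mathbb E\ln(1/Z)=\sum_{j=2}^d\frac1j\ge\ln d+\gamma-1.$$
Substituting in (9) and (8) proves Theorem 1(b). ∎

### 3.2 One-way protocols: the lower bound in Theorem 1(a)

For fixed $\omega$, call the set of inputs $U$ with a given message and a given output $a$ a *cell*. Let $U$ be Haar and let $X$ be its cell. As in (8),
$$\mathbb EL\ge\mathbb E\log(1/\mu(X))-\log d.\tag{10}$$
Define $\tau_X=d(1-\varepsilon)^2\mu(X)^{1/d}\le d$. Write $\tau$ for its value on the random cell. Its law does not depend on Bob's input, so we may choose that input adversarially. We show that $\tau$ is essentially stochastically smaller than a uniform variable on $(0,1)$.

**Safe outputs.** For a cell $X$ with output $a$, let $B_X$ be the set of $\phi\in S$ such that $f_{X,a}$ has average zero on the unit sphere of $\phi^\perp$. This set is invariant under multiplication by phases, and
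$$\int f_{X,a}(\psi)\,\mathbf 1_{B_X}(\phi)\,d\nu=0.\tag{11}$$
The left side of (7) is the integral, over $V\in Y$, of the average of $f_{X,a}$ on the unit sphere of $v_b^\perp$. Consequently, for almost every $(\omega,V)$ and every cell $X$,
$$\text{Bob's answer } b \text{ to the message of } X \text{ satisfies } v_b\in B_X.\tag{12}$$

**A hard input for Bob.** Fix $a\in\{1,\dots,d\}$ and $t\in(0,1)$. Let $w_t$ be the nonnegative unit vector whose first $d-1$ entries equal $\sqrt{t/d}$. Given $U$, draw $V$ from Haar measure conditioned on $Vw_t=u_a$. This input has three properties.

* $V$ is Haar and independent of $\omega$, so (12) holds almost surely.
* $U$ and $V$ are conditionally independent given $u_a$.
* For each $b<d$, the pair $(u_a,v_b)$ has the unitarily invariant law $\nu_t$ on pairs with inner product $\sqrt{t/d}$.

By exactness, Alice outputs $a$ and Bob outputs some $b<d$ with probability $(d-1)t/d^2$. Split this event according to whether $\tau<t$, and use (12) when $\tau\ge t$:
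$$\frac{(d-1)t}{d^2}\le\Pr(\text{Alice outputs }a,\ \tau<t)+d\;\mathbb E_\omega\!\!\sum_{X\text{ with output }a}\!\!\mathbf 1\{t\le\tau_X\}\int f_{X,a}(\psi)\mathbf 1_{B_X}(\phi)\,d\nu_t .$$
Sum over $a$, and call the sum of the last terms $\operatorname{err}(t)$. Then
$$\Pr(\tau<t)\ge(1-1/d)\,t-\operatorname{err}(t).\tag{13}$$

**Bounding the error.** Under $\sigma\otimes\sigma$, the variable $d|\langle\psi,\phi\rangle|^2$ has density $(1-1/d)(1-t/d)^{d-2}$. This is at least $1/e$ on $(0,1)$. Conditioned on the value $t$, the pair has law $\nu_t$ up to a phase on $\phi$, which does not affect membership in $B_X$.

Apply Theorem 2 to (11), with $\alpha=\mu(X)$ and $\beta=1$. Cells of measure zero contribute nothing, so
$$\int_0^1\operatorname{err}(t)\,dt\le ed\;\mathbb E_\omega\sum_X\delta\,\mu(X)=ed\delta .$$

**Conclusion.** Put $\xi=(1-1/d)^2-ed^2\delta=1-O(1/d)$. Integrating (13) against $dt/t$ over $(1/d,1)$ gives $\int_0^1\Pr(\tau<t)\,dt/t\ge\xi$. Averaging (13) over $(1-1/d,1)$ gives $\Pr(\tau<1)\ge\xi$. Therefore
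$$\mathbb E\ln\frac1\tau=\int_0^1\Pr(\tau<t)\frac{dt}t-\int_1^d\Pr(\tau\ge t)\frac{dt}t\ \ge\ \xi-(1-\xi)\ln d=1-O\Big(\frac{\log d}d\Big).$$
Finally,
$$\log(1/\mu(X))=d\log d+d\log(1/\tau)+2d\log(1-\varepsilon).$$
With (10), this gives $\mathbb EL\ge d\log(ed)-O(\sqrt{d\log d})$. ∎

## 4. The matching protocol

Bob may split his POVM into rank-one elements and merge outcomes afterwards. So assume
$$M_b=d\,\pi_b\,|\phi_b\rangle\langle\phi_b|,\qquad \phi_b\in S,$$
where $\pi$ is a probability vector. Put $x_b(\psi)=d|\langle\phi_b,\psi\rangle|^2$. The target distribution is $p_b(\psi)=\pi_bx_b(\psi)$, and $\sum_b\pi_bx_b(w)=1$ for every $w\in S$.

We use the trace distance $D(\psi,u)=\sqrt{1-|\langle\psi,u\rangle|^2}$, which is a metric on rays. A $D$-ball of radius $r\le1$ has measure $r^{2d-2}$. We also use the standard bounds
$$\sum_b\big(p_b(\psi)-p_b(u)\big)_+\le D(\psi,u),\qquad|x_b(\psi)-x_b(u)|\le d\,D(\psi,u),\qquad D(\psi,u)\le|\psi-u|.\tag{14}$$

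### 4.1 The first-fit stage

Let $c=1-4/\sqrt d\ge\frac12$. The parties share a uniform variable $T\in(0,c)$ and an infinite list of independent uniform points of $S$. Put $r=\sqrt{T/d}$.

* **Alice** sends the index $J$ of the first point $u$ in the list with $D(\psi,u)\le r$.
* **Bob** draws $b\sim\pi$ and outputs it if $x_b(u)>T$. Otherwise he *rejects*, and outputs a fresh sample from the distribution
$$\frac{\pi_b\,(x_b(u)-c)_+}{\Delta(u)},\qquad\Delta(u):=\sum_j\pi_j(x_j(u)-c)_+\ge1-c.$$

The test $x_b(u)>T$ says precisely that no state within distance $r$ of $u$ is orthogonal to $\phi_b$.

Given $T$, the index $J$ is geometric with mean $(d/T)^{d-1}$. Hence
$$\mathbb E\log J\le(d-1)\,\mathbb E\log(d/T)=(d-1)\log(ed/c).$$
The Elias delta code is prefix-free and has length at most $\log J+2\log(1+\log J)+1$. The expected message length is therefore at most
$$d\log(ed)+O(\sqrt d).\tag{15}$$

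Let $\tilde p_b(\psi)$ be Bob's output distribution. To correct it later, we need a multiplicative bound that holds even for arbitrarily small Born probabilities.

**Lemma 3.** *There is an absolute constant $C_1\ge1$ such that, for every POVM and all $\psi,\psi',b$,*

(i) $\tilde p_b(\psi)\le(1+C_1/\sqrt d)\,p_b(\psi)$;

(ii) $|\tilde p_b(\psi)-\tilde p_b(\psi')|\le6d^3\,\pi_b\,D(\psi,\psi')$.

*Proof.* (i) Given $T$, the point $u$ is uniform in the ball of radius $r$ about $\psi$. Up to a phase, $u=\sqrt{1-s^2}\,\psi+sw$, where $0\le s\le r$. The vector $w$ is uniform on the unit sphere of $\psi^\perp$ and independent of $T$.

Write $x_b=x_b(\psi)$, and put
$$\xi_b=|\langle\phi_b,w\rangle|,\qquad y_b=\frac{x_b}{(1-\xi_b)^2}.$$
Almost surely $\xi_b<1$. The triangle inequality gives
$$\sqrt{(1-1/d)\,x_b}-\sqrt T\,\xi_b\ \le\ \sqrt{x_b(u)}\ \le\ \sqrt{x_b}+\sqrt T\,\xi_b.\tag{16}$$
We now condition on $w$. The variable $T$ remains uniform on $(0,c)$.

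If $x_b(u)>T$, the right inequality in (16) implies $x_b(u)\le y_b$. Since $T<c$, it follows that
$$\Pr(x_b(u)>T\mid w)\le\frac{\min(y_b,c)}c,\qquad(x_b(u)-c)_+\le(y_b-c)_+ .\tag{17}$$

If $x_b(u)\le T$, the left inequality in (16) implies $T\ge\lambda_bx_b$, where
$$\lambda_b=\frac{1-1/d}{(1+\xi_b)^2},\qquad 0\le1-\lambda_b\le\frac1d+2\xi_b.$$
Since $c-\lambda_bx_b=\lambda_b(c-x_b)+(1-\lambda_b)c$, we get
$$\Pr(x_b(u)\le T\mid w)\le\frac{(c-x_b)_++1/d+2\xi_b}c .$$
Average this over $b\sim\pi$, using
$$\sum_b\pi_b(c-x_b)_+=\Delta(\psi)-\frac4{\sqrt d},\qquad\sum_b\pi_b\xi_b\le\Big(\sum_b\pi_b\xi_b^2\Big)^{1/2}=\frac1{\sqrt d}.$$
With $\Delta_0=\Delta(\psi)-1/\sqrt d>0$, the result is
$$\Pr(\text{Bob rejects}\mid w)\le\Delta_0/c.\tag{18}$$

By (14), we always have $\Delta(u)\ge\Delta(\psi)-r\ge\Delta_0$. Combining this with (17) and (18),
$$\Pr(\text{Bob outputs }b\mid w)\le\pi_b\frac{\min(y_b,c)}c+\frac{\Delta_0}c\cdot\frac{\pi_b(y_b-c)_+}{\Delta_0}=\frac{\pi_by_b}{c}=\frac{p_b(\psi)}{c\,(1-\xi_b)^2}.$$

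It remains to average over $w$. The variable $\xi_b$ is stochastically dominated by the modulus of one coordinate of a uniform unit vector in $\mathbb C^{d-1}$. That modulus has density $2(d-2)z(1-z^2)^{d-3}$. Thus
$$\mathbb E(1-\xi_b)^{-2}\le\int_0^1(1+z)^2\,2(d-2)z(1-z^2)^{d-5}\,dz\le\frac{d-2}{d-4}\Big(1+\frac1{\sqrt{d-3}}\Big)^2.$$
The last step uses that the probability density $2(d-4)z(1-z^2)^{d-5}$ has second moment $1/(d-3)$. This proves (i).

(ii) Given $T$ and $u$, Bob outputs $b$ with probability at most $\pi_b(1+d/(1-c))\le d^{3/2}\pi_b$.

Put $D=D(\psi,\psi')$. If $D<r$, the two balls of radius $r$ share a ball of radius $r-D$. So the total variation distance between the two laws of $u$ is at most
$$1-(1-D/r)_+^{2d-2}\le2dD/r.$$
Finally, $\mathbb E[1/r]=2\sqrt{d/c}\le3\sqrt d$. Multiplying these bounds proves (ii). ∎

### 4.2 The layered stage

Put $\eta=C_1/\sqrt d<1$ and define
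$$q_b(\psi)=\frac{p_b(\psi)-(1-\eta)\,\tilde p_b(\psi)}\eta .$$
By Lemma 3(i), $q(\psi)$ is a probability distribution. By Lemma 3(ii) and (14),
$$|q_b(\psi)-q_b(\psi')|\le d^5\,\pi_b\,|\psi-\psi'|.\tag{19}$$
Bob knows the function $q$. We show that he can sample from $q(\psi)$ exactly with $O(d\log d)$ expected bits.

Let $j_0=\lceil\log(2\sqrt{2d}\,d^5)\rceil$. At layer $k\ge1$, divide $[-1,1]$ into $2^{j_0+k}$ equal intervals in each of the $2d$ real coordinates. The resulting cubes are nested across layers and have diameter at most $2^{-k}d^{-5}$.

Let $\ell_{k,b}$ be the infimum of $q_b$ over the unit vectors in the layer-$k$ cube containing $\psi$, and let $\ell_{0,b}=0$. These numbers are nondecreasing in $k$. By (19),
$$q_b(\psi)-2^{-k}\pi_b\le\ell_{k,b}\le q_b(\psi)\qquad(k\ge1).$$

Starting from 0, lay half-open intervals of lengths $\ell_{k,b}-\ell_{k-1,b}$ end to end, in lexicographic order of $(k,b)$. Label each interval by $b$. They tile $[0,1)$, and those labelled $b$ have total length $q_b(\psi)$. The intervals of layers $1,\dots,k$ cover $[0,1-2^{-k})$, and Bob can compute them from the layer-$k$ cube.

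The parties share a uniform variable $Y\in[0,1)$. Let $K$ be the least $k\ge1$ with $Y<1-2^{-k}$, so that $\mathbb EK=2$. Alice sends her layer-$K$ cube, using $2d(j_0+K)$ bits. Bob outputs the label of the interval containing $Y$. His output has law $q(\psi)$, and Alice uses no information about the POVM.

### 4.3 The complete protocol

Using shared randomness, run the first-fit stage with probability $1-\eta$ and the layered stage with probability $\eta$. The output law is exactly $(1-\eta)\tilde p+\eta q=p$. By (15), the expected length on every input is at most
$$d\log(ed)+O(\sqrt d)+\eta\cdot O(d\log d)=d\log(ed)+O(\sqrt d\,\log d).$$
This completes the proof of Theorem 1. ∎

## 5. Two other cost measures

### Alphabet size fixed by the shared randomness

In [6], the shared variable determines an alphabet size $l_\omega$, and the cost is $\mathbb E\log l_\omega$. Theorem 1(a) holds for this cost too. The lower bound follows by using $\lceil\log l_\omega\rceil$ bits.

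For the upper bound, only the first-fit encoder needs to change. Put $r'=r/d$. A maximal $r'$-separated set of rays has at most $(2/r')^{2d-2}$ elements. By a union bound over this set, a random list of $\lceil Cd\,r^{-(2d-2)}\log(d/r)\rceil$ points comes within $r-2r'$ of each of its elements with positive probability. Fix such a list. It comes within $r-r'$ of every state.

Rotate the list by a shared Haar unitary. Alice draws $\psi'$ uniformly within distance $r'$ of $\psi$, and sends the first listed point $u$ within $r-r'$ of $\psi'$.

We still have $D(\psi,u)\le r$. Given $T$, the law of $u$ is still invariant under unitaries fixing $\psi$. These are the only properties of the encoder used in Lemma 3(i). Lemma 3(ii) loses a factor $d$, by comparing the laws of the perturbed points. Both (15) and (19) remain valid.

### Information in hidden-variable models

An *ontological model* of task P is a Markov kernel from $\psi$ to a variable $\Lambda$ in a standard Borel space, together with measurable response probabilities, depending on $\Lambda$ and the POVM, that reproduce the Born rule. Montina [9] related the mutual information in such models to communication cost.

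**Corollary 4.** *For uniform $\Psi\in S$, the infimum of $I(\Psi;\Lambda)$ over all ontological models is $d\log(ed)+O(\sqrt d\log d)$.*

*Proof.* For the upper bound, let $\Lambda$ consist of $\omega$ and the message in our protocol. Then $I(\Psi;\Lambda)\le H(\text{message}\mid\omega)\le\mathbb EL$.

Conversely, suppose a model has $I=I(\Psi;\Lambda)<\infty$. By the channel simulation theorem of Li and El Gamal [16], shared randomness and a prefix-free message of average length at most $I+\log(I+1)+5$ let Bob generate $\Lambda$ with the correct conditional law, for almost every $\psi$. On the exceptional null set, Alice uses the protocol of Section 4 instead, indicating the choice with one extra bit.

This gives an exact protocol for P, and hence for B. The proof in Section 3.2 uses only exactness and the average length for Haar-random $U$. Therefore
$$I+\log(I+1)+6\ge d\log(ed)-O(\sqrt{d\log d}),$$
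which gives the claim. ∎

## References

1. E. Koyuncu and H. Jafarkhani, *Very low-rate variable-length channel quantization for minimum outage probability*, arXiv preprint, October 2012.
2. G. Brassard, R. Cleve and A. Tapp, *The cost of exactly simulating quantum entanglement with classical communication*, Phys. Rev. Lett. 83 (1999), 1874; arXiv:quant-ph/9901035.
3. S. Massar, D. Bacon, N. Cerf and R. Cleve, *Classical simulation of quantum entanglement without local hidden variables*, Phys. Rev. A 63 (2001), 052305; arXiv:quant-ph/0009088.
4. B. Toner and D. Bacon, Phys. Rev. Lett. 91 (2003), 187904; M. Renner, A. Tavakoli and M. T. Quintino, Phys. Rev. Lett. 130 (2023), 120801.
5. C. de Gois, T. S. R. Santos and C. Vieira, *Quantum communication and Bell nonlocality require infinite classical communication to simulate*, arXiv:2609.04182.
6. R. Castellano, P. Sekatski and N. Brunner, *The cost of classically simulating quantum communication is as high as it could be*, arXiv:2610.19060.
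7. A. Montina, *Communication cost of classically simulating a quantum channel with subsequent rank-1 projective measurement*, arXiv:1110.5944.
8. A. Montina and S. Wolf, *Lower bounds on the communication complexity of two-party (quantum) processes*, arXiv:1401.4126; *Necessary and sufficient optimality conditions for classical simulations of quantum communication processes*, arXiv:1402.6299.
9. A. Montina, *Epistemic view of quantum states and communication complexity of quantum channels*, arXiv:1206.2961.
10. A. Ibiapina, C. Gomes, A. Pio, S. Belo and E. Ferreira, *An orthogonality inequality in $\mathbb{RP}^{n-1}$ and the double-cap conjecture*, arXiv:2610.27523.
11. E. DeCorte and O. Pikhurko, *Spherical sets avoiding a prescribed set of angles*, arXiv:1502.05030.
12. W. Beckner, *Inequalities in Fourier analysis*, Ann. of Math. 102 (1975), 159–182.
13. *NIST Digital Library of Mathematical Functions*, Chapter 10.
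14. G. Bianchi and M. Kelly, *The Blaschke–Santaló inequality*, arXiv:1312.0244.
15. M. Steiner, *Towards quantifying non-local information transfer: finite-bit non-locality*, Phys. Lett. A 270 (2000), 239–244.
16. C. T. Li and A. El Gamal, *Strong functional representation lemma and applications to coding theorems*, IEEE Trans. Inf. Theory 64 (2018), 6967–6978.
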